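# Rational homology 3-spheres of order less than 16 and irreducible representations in SL(2,ℂ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed 3-manifold whose first homology has order less than 16, or odd order less than 35, has an irreducible representation of its fundamental group in $SL(2,\mathbb C)$, unless it is the connected sum of $S^3$ or a lens space with copies of $\mathbb{RP}^3$. Both bounds are sharp. We also treat every prime order: a manifold without such a representation is either a lens space or maps with degree one onto one of Motegi's graph manifolds. The proofs combine holonomy perturbations in instanton knot homology with the Reidemeister torsion of lens spaces.

## Introduction

A 3-manifold is *$SL(2,\mathbb C)$-reducible* if its fundamental group has no irreducible representation in $SL(2,\mathbb C)$. Zentner [Zen] proved that $S^3$ is the only integer homology sphere with this property. Among rational homology spheres there are obvious examples: the connected sums of $S^3$ or a lens space with any number of copies of $\mathbb{RP}^3$. We call these *standard*.

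Ghosh, Sivek and Zentner showed that there are no other examples when $H_1$ is 2-torsion or 3-torsion [GSZ1], or when $|H_1|<5$ [GSZ2]. We determine the optimal bound.

**Theorem 7.1.** *Let $Y$ be a rational homology 3-sphere such that $|H_1(Y)|$ is less than $16$, or is odd and less than $35$. If $Y$ is not standard, then there is an irreducible representation $\pi_1(Y)\to SL(2,\mathbb C)$. Both bounds are sharp.*

A *Motegi manifold* is obtained by gluing the exteriors of two non-trivial torus knots so that the meridian of each is the Seifert fibre of the other. These manifolds are $SL(2,\mathbb C)$-reducible [Mot]. For knots of types $(a,b)$ and $(c,d)$ the first homology has order $abcd\pm1$, and both signs occur, depending on chirality. In prime order they account for all exceptions.

**Theorem 5.4.** *Let $p$ be a prime. Every $SL(2,\mathbb C)$-reducible closed 3-manifold with first homology $\mathbb Z/p$, other than a lens space, maps with degree one onto a Motegi manifold. Such a manifold exists if and only if $p=abcd\pm1$ with $a,b,c,d\ge2$ and $\gcd(a,b)=\gcd(c,d)=1$.*

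The primes below $100$ of this form are $37,59,61,71,73,83,89$. Previously the conclusion was known for $p=2,3$.

**Remark.** We do not determine all composite orders that occur. Nor do we settle whether every integer homology sphere other than $S^3$ has an irreducible $SU(2)$-representation.

### Strategy of the proof

As in [Zen, GSZ1, GSZ2], geometrization and degree one maps reduce the problem to a toroidal manifold $M_1\cup M_2$. In the main case, filling either side along the longitude of the other gives a lens space.

The lines on which one of the longitudes is central cut the pillowcase into cells. Each cell can be crossed vertically avoiding the irreducible representations of $M_1$, or horizontally avoiding those of $M_2$. From these crossings we build closed curves which show that certain slopes have instanton knot homology of minimal dimension on one of the two sides. This alternative is modelled on the L-space gluing theorem of [HRRW]. The use of a curve that halves the area of the pillowcase to bound instanton knot homology is due to Sivek and Zentner [SZ1, §4], and appears also in [GSZ2].

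Two such slopes force the Alexander polynomial to be that of a torus knot. A third gives a genus bound, and theorems of Baker [Bak] and Hedden [Hed] then show that one side is Seifert fibred.

### Outline of the paper

Section 1 contains the gauge theory and Section 2 constructs the curves. Section 3 carries out the reduction. Section 4 studies knots in lens spaces, and Section 5 treats prime order. Section 6 deals with longitudes that are not null-homologous. Section 7 proves the main theorem.

## 1. Instanton knot homology and curves in the pillowcase

A *knot manifold* is a compact, connected, oriented, irreducible 3-manifold $M$ with $b_1=1$ whose boundary is an incompressible torus. We write $\lambda$ for its rational longitude, $o$ for the order of $\lambda$ in $H_1(M)$, and $T$ for the torsion subgroup of $H_1(M)$. Dehn fillings are denoted $M(s)$, and $\Delta$ is the distance between slopes.

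In this section $o=1$. Then $H_1(M)=\mathbb Z\oplus T$, where $\mathbb Z$ is the image of $H_1(\partial M)$. The *height* of a class is its component in $\mathbb Z$, up to sign, so a slope $s$ has height $\Delta(s,\lambda)$. To *twist* a representation is to multiply it by $(-1)^{\text{height}}$. Let $g\ge1$ be the minimal genus of a Seifert surface. Let $D(t)$ be the Alexander polynomial, normalised by $D(0)\ne0$ and $D(1)=|T|$.

The pillowcase is $P=\operatorname{Hom}(\pi_1\partial M,U(1))$ modulo inversion. Its four *corners* are the central representations. Let $X(M)\subset P$ be the closure of the image of the irreducible $SU(2)$-representations of $\pi_1M$.

The abelian representations map onto the *abelian arc* $\{\lambda=1\}$. A point of this arc other than a corner extends to $|T|$ characters $\chi$ of $\pi_1M$. We call it *non-degenerate* if $H^1(M;\mathbb C_{\chi^2})=0$ for all of them. This is an open condition.

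Let $KHI(M,s)$ be the sutured instanton homology of $M$ with two sutures of slope $s$ [KM]. We use four known facts.

**(F1)** $KHI(M,s)\neq0$ for every $s$, since this sutured manifold is taut [KM, Theorem 7.12].

**(F2)** If $s$ has height $x\ge1$, then $\dim KHI(M,s)\ge\dim I^\#(M(s))\ge x|T|$ [LY1]. We call $s$ *simple* if $\dim KHI(M,s)=x|T|$. No slope of height one is simple, because $KHI$ detects the unknot in instanton L-spaces [LY2].

**(F3)** If $T=0$ and $s$ has height $x\ge1$, a Seifert surface grades $KHI(M,s)$. The extreme non-zero degrees differ by $x+2g-1$, and the graded Euler characteristic is
$$P_x(t)=D(t)\,\frac{1-t^x}{1-t}$$
up to a unit [LY2, LY3]. So if $s$ is simple, then $P_x$ has non-negative coefficients and $\deg D=2g$.

**(F4)** If $M(\lambda)$ contains no non-separating sphere, then some $SU(2)$-representation of $\pi_1M$ sends $\lambda$ to $-1$. This is [KM, Theorem 7.21] applied to the prime summand with $b_1=1$; on the other summands the bundle has torsion Chern class and so is flat. If $M(\lambda)$ is irreducible, then every path in $P$ between the two corners where $\lambda=-1$ meets $X(M)$ or the abelian arc ([Zen, §7], [LPZ], [GSZ1, §3]).

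Let $c_s\subset P$ be the circle on which $s$ is traceless. The next statement adapts the argument of [SZ1, §4] and [GSZ2] to arbitrary slopes.

**Proposition 1.1.** *Let $c\subset P$ be a smoothly embedded circle that misses the corners and $X(M)$. Suppose that $c$ is isotopic to $c_s$ in the complement of the corners and divides $P$ into two discs of equal area. If $c$ meets the abelian arc transversely in $x$ non-degenerate points, then $\dim KHI(M,s)\le x|T|$.*

*Proof.* Let $F$ be a punctured torus and $B=F\times S^1$. Glue $B$ to $M$ along a collar $[0,1]\times T^2$, with $S^1$ parallel to $s$, and call the result $Z$. Let $v$ be dual to a non-separating curve in $F$. By [KM, §7], $\dim I^v(Z)=2\dim KHI(M,s)$.

The projectively flat connections on $B$ are irreducible and form a circle that doubly covers $c_s$. At each of them $H^1(B;\mathrm{ad})$ is one-dimensional and maps onto the tangent line of $c_s$.

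By Moser's argument, an area-preserving isotopy supported away from the corners takes $c_s$ to $c$. Approximate its final map in $C^1$ by a composition $\phi$ of equivariant shearing maps ([Zen, §3] for $C^0$, [SZ1] for $C^1$). Then $\phi(c_s)$ still misses $X(M)$ and meets the abelian arc transversely in $x$ non-degenerate points.

By [Zen, §2], a holonomy perturbation in the collar relates the holonomies at its two ends by $\phi$. The perturbed Chern–Simons function on $Z$ therefore has exactly $2x|T|$ critical points. All of them are abelian on $M$. It suffices to show that they are non-degenerate, for they then generate a complex computing $I^v(Z)$.

Let $A$ be a critical point and let $a$ solve the linearised equation. On the collar $A$ is diagonal, and the equation splits according to $\mathfrak{su}(2)=\mathbb R\oplus\mathbb C$.

The perturbation term pulls back to zero on each slice $\{r\}\times T^2$. There $A$ is flat, and it is non-central because shearings fix the corners. So each slice is acyclic with coefficients in the $\mathbb C$-summand. After subtracting some $d_A\xi$, the $\mathbb C$-component of $a$ has the form $\eta\,dr$. Such a form does not affect holonomies within slices, so the equation says that it is $d_A$-closed. Then $\eta$ is parallel on each slice, and so vanishes.

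For the $\mathbb R$-component, the Stokes computation of [Zen, §2] shows that the classes of $a$ at the two ends of the collar are related by $d\phi$. By non-degeneracy, $H^1(M;\mathrm{ad})$ is the tangent line of the abelian arc. Transversality now forces the classes of $a$ on $M$ and on $B$ to vanish, and then $a$ is exact on the collar too. The three primitives can be matched, because every parallel section over $T^2$ extends over the collar and $M$. Hence $a$ is exact on $Z$. ∎

## 2. An alternative for slopes on a splitting torus

Let $Y=M_1\cup M_2$ be a rational homology sphere without irreducible $SU(2)$-representations, where the $M_i$ are knot manifolds with $o_1=o_2=1$. Put $p=\Delta(\lambda_1,\lambda_2)\ge1$.

We use coordinates $(x,y)$ in which $\lambda_1\mapsto e^{i\pi x}$ and $\lambda_2\mapsto e^{i\pi y}$. Then $P$ is the quotient of $\mathbb R^2$ by $-1$ and $2L$, where
$$L=\{(\varphi(\lambda_1),\varphi(\lambda_2)):\varphi\in H^1(T^2;\mathbb Z)\}=\{(x,y)\in\mathbb Z^2: x\equiv ny \bmod p\}$$
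for some $n$ prime to $p$. The corners lift to $L$. For $p\ge2$ we take $0<n<p$. Reversing $\lambda_1$ replaces $n$ by $p-n$.

A primitive vector $w=(w_1,w_2)\in L$ corresponds to a class $\varphi$. Its kernel is a slope $s_w$ of height $|w_1|$ in $M_1$ and $|w_2|$ in $M_2$. Let $\ell$ be linear with $\ell(w)=0$ and $\ell(L)=\mathbb Z$. The circle $c_{s_w}$ lifts to the line $\mathfrak l=\{\ell=\frac12\}$.

The lines $x\in\mathbb Z$ and $y\in\mathbb Z$ are called *vertical* and *horizontal*. They cut the plane into *cells*, and the strip $j\le y\le j+1$ is *row* $j$. The abelian arc of $M_1$ lifts to the lines with $x$ even, and that of $M_2$ to the lines with $y$ even. Let $X_i\subset\mathbb R^2$ be the preimage of $X(M_i)$.

We call $M_1$ *regular at* $\varepsilon=\pm1$ if every $SU(2)$-representation with $\lambda_2\mapsto\varepsilon$ is abelian, and every non-corner point of its abelian arc with $\lambda_2=\varepsilon$ is non-degenerate. It is *regular* if this holds for both signs. The same definitions apply to $M_2$ with the indices exchanged.

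**Lemma 2.1.** *If $M_1$ is regular at $\varepsilon$, then $X_1$ meets the lines $e^{i\pi y}=\varepsilon$ only in corners. If also $2T_1=0$, then $X_1$ misses these lines, and the abelian points near the corners are non-degenerate. The same holds for $M_2$.*

*Proof.* Consider a central representation, or an abelian one over a non-degenerate point. The space of $\mathfrak{su}(2)$-valued cocycles there has dimension 3, and so does the smooth family of abelian representations through it. So it is not a limit of irreducible representations.

If $2T_1=0$, every abelian representation over a corner is central. Moreover $\chi^2$ factors through $\mathbb Z$, so non-degeneracy near the corners follows from $D(1)\ne0$. ∎

Twisting shows that $X_1$ is invariant under translation by $(0,p)$, and $X_2$ under $(p,0)$. Put
$$L'=2L+\mathbb Z(p,0)+\mathbb Z(0,p),\qquad X_i'=X_i+L'.$$
If $p$ is odd, then $L'=L$. If $p$ is even, then $X_i'=X_i$. The sets $X_i'$ are invariant under the half-turn about any point of $\frac12L'$.

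A *vertical passage* of a cell is a path through its interior, from the open bottom edge to the open top edge, that misses $X_1'$. A *horizontal passage* joins the open left and right edges and misses $X_2'$.

**Lemma 2.2.** *Suppose that $2T_1=0$, that $M_1$ is regular at $+1$, and that $X_1'$ misses the open horizontal edges. Then every cell has a vertical or a horizontal passage.*

*Proof.* At a point of $X_1\cap X_2$ two representations glue, so both are abelian and $y$ is even. Hence $X_1\cap X_2=\emptyset$ by Lemma 2.1. The translation symmetries then give $X_1'\cap X_2'=\emptyset$.

If a cell has no vertical passage, some component of its intersection with $X_1'$ meets both vertical sides. A small neighbourhood of this component contains a horizontal passage. ∎

We will construct two kinds of curves in $\mathbb R^2\setminus L$.

- A *1-good* curve misses $X_1'$ and crosses each vertical line once, transversely, on or very near a horizontal line. It is used when $M_1$ is regular and $2T_1=0$.
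- A *2-good* curve misses $X_2'$ and crosses each horizontal line once, transversely, at a vertex of the grid. It is used when $M_2$ is regular.

In both cases the crossings with the relevant abelian arc are non-degenerate.

A curve is *admissible* for $w$ if it is invariant under translation by $2w$, projects to an embedded circle isotopic to $c_{s_w}$, and encloses signed area zero with $\mathfrak l$ over one period. By Proposition 1.1, an admissible $i$-good curve gives $\dim KHI(M_i,s_w)\le|w_i||T_i|$. Piecewise smooth curves suffice, since a small error in area caused by smoothing can be corrected.

**Lemma 2.3.** *Let $p$ be even, $w=(n,1)$ and $R=[\frac p2,\frac p2+n]\times[0,1]$.*

*(a) If $M_1$ is regular, $2T_1=0$, and some cell of $R$ has a vertical passage, then $s_w$ is simple for $M_1$.*

*(b) If $M_2$ is regular and every cell of $R$ has a horizontal passage, then $s_w$ is simple for $M_2$.*

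*Proof.* The points $u_j=(\frac p2+jn,j)$ lie on $\mathfrak l$ and in $\frac12L'$. We join $u_0$ to $u_1$ within $R$. In case (a), run just above the bottom of $R$, through the passage, and just below the top. In case (b), use the passages and segments of vertical lines. Extend the path by half-turns about the $u_j$.

The resulting curve is good, and its signed area vanishes by symmetry. The other lifts of its projection are its translates by multiples of $(p,0)$, which are disjoint from it because $n<p$. It is isotopic to $\mathfrak l$ because the open rows contain no corners. ∎

**Lemma 2.4.** *Let $p$ be odd and $n\le p-2$. Let $w=(n,1)$, or let $w=(2n-p,2)$ with $2n>p$. If both $M_i$ are regular and $2T_1=0$, then $s_w$ is simple for $M_1$ or for $M_2$.*

*Proof.* Put $\delta=w_1/w_2$. The bound on $n$ gives
$$\delta+2\le p/w_2.\tag{2.1}$$
The line $\mathfrak l$ meets the middle of row $j$ at $Z_j=(z_j,j+\frac12)$, where $z_{j+1}-z_j=\delta$.

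Among the vectors of $L$ with $\ell=1$, every integer occurs as a second coordinate if $w_2=1$, and exactly the odd integers occur if $w_2=2$. Hence $2Z_j\in L=L'$. So the half-turn $\sigma$ about $Z_0$ preserves both $X_i'$, and so does translation by $w$.

Let $\gamma_j\in[0,\infty]$ be the distance from $Z_j$ to the union of the cells of row $j$ that have a vertical passage. Then $\gamma_{j+w_2}=\gamma_j$. Choose $r_j\ge0$, periodic of period $w_2$, with $r_0+r_1=\delta$, such that

- $r_j>\gamma_j$ for all $j$, if $\gamma_0+\gamma_1<\delta$;
- $r_j\le\gamma_j$ for all $j$, otherwise.

Put $a_j=z_j-r_j$, so that $a_{j+1}=z_j+r_j$.

*First case.* We may assume $a_j\notin\mathbb Z$. This is automatic for $w_2=1$ and generic for $w_2=2$. In row $j$, some cell with a vertical passage overlaps the interval $(a_j,a_{j+1})$. Join $(a_j,j)$ to $(a_{j+1},j+1)$ through it, as in Lemma 2.3(a).

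Doing this periodically gives a $w$-invariant 1-good curve $c$. The curve $\sigma c$ passes through the same points $(a_j,j)$. Let $\tilde c$ follow $c$ and $\sigma c$ alternately, each for one period $w$.

*Second case.* By Lemma 2.2, every cell of row $j$ that overlaps $(a_j,a_{j+1})$ has a horizontal passage. Join $(\lceil a_j\rceil,j)$ to $(\lceil a_{j+1}\rceil,j+1)$ using these passages and vertical segments. This gives a $w$-invariant 2-good curve $c$. The curve $\sigma c$ passes through the points $(\lfloor a_j\rfloor,j)$.

Some interval $[a_j,a_{j+1}]$ contains an integer $i$, and both curves meet the segment $\{i\}\times(j,j+1)$. Let $\tilde c$ follow $c$ and $\sigma c$ alternately, switching along this segment and its translates by multiples of $w$.

It remains to check, in both cases, that $\tilde c$ is admissible.

*Area.* The curves $c$ and $\sigma c$ contribute opposite signed areas, and the connecting segments cancel.

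*Embedding.* In row $j$, the curve lies in the corridor $|x-z_j|<r_j+1$. This corridor is invariant under $w$ and $\sigma$. So the other lifts lie in its translates by vectors of $L$ with $\ell\ne0$, one in each translate. In any row, neighbouring corridors have centres $p/w_2$ apart, and their half-widths sum to $\delta+2$. They are disjoint by (2.1).

*Isotopy class.* The curve crosses each horizontal line at distance less than $\frac\delta2+1\le\frac p{2w_2}$ from the point where $\mathfrak l$ does. The corners on that line are at distance at least $\frac p{2w_2}$ from that point. Hence $\tilde c$ is isotopic to $\mathfrak l$ in the complement of $L$. ∎

**Theorem 2.5.** *Suppose that both $M_i$ are regular and $2T_1=0$. Then $p\ge5$ and $2\le n\le p-2$. The two slopes at distance one from $\lambda_2$ that have heights $n$ and $p-n$ in $M_1$ are both simple for $M_1$.*

*Proof.* Suppose first that $p=1$. A vertical passage of $[0,1]^2$, together with parts of the horizontal edges, joins $(\frac12,0)$ to $(\frac12,1)$. Extend this path by half-turns. The result is an admissible curve for the slope $\lambda_1$ that misses both $X_1'$ and the abelian lines of $M_1$. Then $KHI(M_1,\lambda_1)=0$, contradicting (F1). In the same way, a horizontal passage gives $KHI(M_2,\lambda_2)=0$. So $p\ge2$ by Lemma 2.2.

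If $n\equiv\pm1\bmod p$, orient $\lambda_1$ so that $n=1$. By Lemmas 2.2–2.4, the slope $s_{(1,1)}$ is simple on one side. It has height one on both sides, contradicting (F2). So $2\le n\le p-2$, which forces $p\ge5$.

Now apply the same lemmas to $(n,1)$, for both orientations of $\lambda_1$. These slopes have height one in $M_2$, so they must be simple for $M_1$. ∎

## 3. Minimal exceptional manifolds

Call a rational homology sphere *exceptional* if it is $SL(2,\mathbb C)$-reducible and not standard. Call it *minimal* if, in addition, every degree one map from it to an exceptional manifold is a homotopy equivalence.

Degree one maps are surjective on $\pi_1$, so they preserve $SL(2,\mathbb C)$-reducibility. In an infinite sequence of degree one maps, all but finitely many are homotopy equivalences [Rong, Theorem 3.9]. So every exceptional manifold maps with degree one onto a minimal one.

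**Lemma 3.1.** *Let $Y$ be minimal, with $|H_1(Y)|$ divisible by neither $16$ nor $18$. Then $Y$ is irreducible and contains an incompressible torus. For every splitting $Y=M_1\cup M_2$ along such a torus, with $p=\Delta(\lambda_1,\lambda_2)$, the following hold.*

1. $|H_1(Y)|=o_1o_2|T_1||T_2|\,p$, *and $o_i$ divides $|T_i|$.*
2. $2T_1=0$ *or* $2T_2=0$.
3. *If $o_2=1$, then $M_1(\lambda_2)$ is standard, and symmetrically.*

*Proof.* A free product of two cyclic groups of order greater than 2 has irreducible $SU(2)$-representations. So an $SL(2,\mathbb C)$-reducible sum of lens spaces is standard. Therefore some prime summand of $Y$ is exceptional, and $Y$ is prime by minimality.

It is not hyperbolic, since the holonomy would lift to $SL(2,\mathbb C)$. By [SZ2, Theorem 1.2], a non-standard Seifert fibred rational homology sphere without irreducible $SU(2)$-representations has base $S^2(2,4,4)$, or has base $S^2(3,3,3)$ and even order. Its order is then divisible by 16 or 18. So geometrization provides the torus.

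Statement (1) follows from the Mayer–Vietoris sequence. For (2), note that $H_1(M_i,\partial M_i)\cong T_i$, so $\pi_1Y$ surjects onto $T_1*T_2$. For (3), pinching $M_2$ onto a solid torus gives a degree one map $Y\to M_1(\lambda_2)$ that kills the non-trivial element $\lambda_2$. ∎

The next proposition rules out trouble from $\mathbb{RP}^3$ summands. The idea of examining the components of the representations with $\lambda_2\mapsto-1$ comes from [GSZ1].

**Proposition 3.2.** *If $o_1=o_2=1$ in Lemma 3.1, then both $M_i$ are regular.*

*Proof.* Write $\pi_1M_1(\lambda_2)=\langle x_0\rangle*\dots*\langle x_r\rangle$, with $x_1,\dots,x_r$ of order two. Its $SU(2)$-representations are abelian.

If a character $\psi$ of this group is non-trivial on at most one factor, then $H^1(M_1(\lambda_2);\mathbb C_\psi)=0$. By Mayer–Vietoris, $H^1(M_1;\mathbb C_\psi)=0$ too, provided $\psi$ is non-trivial on the boundary. So $M_1$ is regular at $+1$. If $p$ is odd, twisting shows that it is regular. The same holds for $M_2$. From now on $p$ is even.

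Lift the $x_j$ to $\pi_1M_1$. The variety $R^-$ of $SL(2,\mathbb C)$-representations with $\lambda_2\mapsto-1$ is a product over $j$. Its $j$-th factor is the solution set of an equation $\xi_j^{\operatorname{ord}x_j}=\pm1$ with a fixed sign.

If at most one of these equations has non-central solutions, then $M_1$ is regular as above. So if $M_1$ is not regular, then $M_1(\lambda_2)$ is reducible, and for some $j\ge1$ the equation reads $\xi_j^2=-1$.

Each component of $R^-$ is a product of semisimple conjugacy classes. It contains a diagonal unitary representation, and any two of its points are joined by a chain of affine lines. Let $\mu$ be a slope dual to $\lambda_2$. On each component the polynomial $f=\operatorname{tr}\rho(\mu)$ is therefore constant or onto $\mathbb C$. Call $M_1$ *full* if $f$ is onto on some component. We record three facts, which have analogues for $M_2$.

(i) *If $M_1$ is full, then $X_2$ meets the lines with $y$ odd only in corners.* Indeed, any other point of these lines extends to an $SL(2,\mathbb C)$-representation of $M_1$. A representation of $M_2$ with $y$ odd is irreducible, and the two would glue.

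(ii) *If $M_1$ is not full, then $X_1$ meets the lines with $y$ odd only where $x$ is even.* Indeed, $f$ then takes only values that it takes on diagonal representations.

(iii) *If $p\ge4$ and $M_1$ is not regular, then it is full.* Take $j\ge 1$ with equation $\xi_j^2=-1$. The lift of $x_j$ has height $p/2$ modulo $p$, so it links the core of the filling with linking number $\frac12$. Hence the character $\exp(2\pi i\operatorname{lk}(\,\cdot\,,x_j))$ is $-1$ on $\mu$ and on $x_j$, and is $1$ on the other generators. Multiplying by it preserves each component of $R^-$ and negates $f$. Since $p\ge4$, some diagonal representation in $R^-$ has $f\ne0$.

Suppose now that $M_1$ is full.

If $M_2$ is regular, then $X_2$ misses the lines with $y$ odd. For non-corner points this is (i), and a representation over a corner is abelian and so has $y$ even. Then every cell has a horizontal passage, and Lemma 2.3(b) contradicts (F2). So $M_2$ is not regular.

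If $p\ge4$, then $M_2$ is full by (iii). There is a non-corner point with $x$ and $y$ odd. It extends irreducibly over both sides, a contradiction.

If $p=2$, we use that two reducible fillings of a knot manifold have distance at most one [GL]. So both $M_i(\lambda_i)$ are irreducible. By (F4), $X_2$ meets the segment from $(1,1)$ to $(3,1)$. By (i) and twisting, it contains $(1,1)$. So $M_2$ is full by (ii), and symmetrically $(1,1)\in X_1$. The two irreducible representations at this point glue, a contradiction.

Thus neither side is full, and by (iii) only $p=2$ remains. Label the sides so that $2T_1=0$. By (ii) and Lemma 2.1, $X_1$ misses the open horizontal edges and $X_2$ misses the open vertical edges. Lemma 2.2 gives a passage of the cell $[1,2]\times[0,1]$.

Suppose that it is vertical. If $M_1$ is regular, Lemma 2.3(a) contradicts (F2). Otherwise $M_1(\lambda_1)$ is irreducible by [GL]. The passage and the horizontal edges join $(1,1)$ to $(1,0)$, and a half-turn about $(1,0)$ continues this path to $(1,-1)$. The path misses $X_1$ and lies in $0<x<2$, contradicting (F4).

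If the passage is horizontal, we argue in the same way, using Lemma 2.3(b) or a path from $(1,1)$ through $(2,1)$ to $(3,1)$. ∎

## 4. Knots in lens spaces with two simple slopes

In this section $M$ is a knot manifold with $H_1(M)=\mathbb Z$, and $M(\mu)$ is a lens space of order $p\ge3$. Let $K$ be the core of this filling. We write $\langle k,m\rangle=\mathbb Z_{\ge0}k+\mathbb Z_{\ge0}m$.

**Proposition 4.1.** *Suppose that two slopes at distance one from $\mu$, of heights $n$ and $p-n$ with $0<n<p$, are simple. Then there are coprime integers $k,m\ge2$, prime to $p$, with the following properties.*

1. $km\in\{n,p-n\}$ *and* $2g=(k-1)(m-1)$.
2. *The height of every simple slope lies in $\langle k,m\rangle$.*
3. $p-km=\alpha k+\beta m$ *with $\alpha,\beta\ge1$. In particular $p\ge km+k+m\ge11$.*
4. *$K$ is homologous to a knot on the Heegaard torus with winding numbers $m$ and $k$.*

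*Proof.* Identify $H_1(M(\mu))$ with $\mathbb Z/p$ using a generator of $H_1(M)$. Orient the cores $C_1,C_2$ of the Heegaard splitting so that their classes $k,m$ satisfy $1\le k,m\le p/2$. These are prime to $p$, and $[K]=\pm n$.

The linking number of $C_1$ with $C_2$ is $\pm1/p$, and so is that of $K$ with the generator. Hence $km\equiv\pm n$. After exchanging $n$ and $p-n$ if necessary, $km\equiv n \bmod p$.

We compute the Reidemeister torsion of the lens space in two ways ([Tur]; compare [Kad], [Ras], [RR]). This gives a sign and an integer $c$ such that
$$\frac{D(\zeta)}{(1-\zeta)(1-\zeta^n)}=\frac{\pm\zeta^c}{(1-\zeta^k)(1-\zeta^m)}\tag{4.1}$$
for all $p$-th roots of unity $\zeta\ne1$.

Put $N=1+t+\dots+t^{p-1}$. By (F3), $P_n$ and $P_{p-n}$ have non-negative coefficients. Moreover
$$P_n+t^nP_{p-n}=ND\equiv N \pmod{t^p-1}.$$
So the reduction of $P_n$ modulo $t^p-1$ has coefficients 0 and 1. Also $ND$ is a sum of $p$ monomials, one in each residue class.

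Consider
$$R=\sum_{0\le i<m}\ \sum_{0\le j<k}t^{ik+jm},$$
and let $r\colon\mathbb Z/p\to\mathbb Z$ give the coefficients of its reduction. By (4.1), $P_n(\zeta)=\pm\zeta^cR(\zeta)$. So $r$ takes only two values, which differ by one. We call them *high* and *low*. We have
$$(1-t^k)R=\sum_{0\le j<k}t^{jm}-\sum_{k\le j<2k}t^{jm},$$
and these exponents are distinct modulo $p$ because $2k\le p$. The same holds with $k$ and $m$ exchanged. It follows that

- $r(jm)$ is high for $0\le j<k$;
- $r(ik-m)$ is low for $0\le i<m$;
- $r(ik)$ is low for $m\le i<2m$.

Suppose that $ik\equiv\pm jm$ with $0<i<m$ and $0<j<k$. With the plus sign, $r$ is both high and low at $ik-m\equiv(j-1)m$. With the minus sign, it is both high and low at $(m+i)k\equiv(k-j)m$.

So no such congruence holds, and the $km$ exponents of $R$ are distinct modulo $p$. Therefore $\gcd(k,m)=1$ and $km<p$, whence $km=n$.

Next let
$$D_0=\frac{(1-t)(1-t^{km})}{(1-t^k)(1-t^m)},\qquad\text{so that}\qquad \frac{D_0}{1-t}=\sum_{x\in\langle k,m\rangle}t^x.$$
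By (4.1), $D\equiv\pm t^cD_0+eN \pmod{t^p-1}$ for some integer $e$. Setting $t=1$ shows that the sign is $+$ and $e=0$. Thus
$$ND-t^cND_0=(1-t^p)NQ$$
for a Laurent polynomial $Q$.

Since $p>km$ lies in $\langle k,m\rangle$, the polynomial $ND_0$ also has exactly one monomial in each residue class. Restrict the last identity to one class and differentiate at $t=1$. The two exponents differ by $-pQ(1)$, which is independent of the class. Hence $D=D_0$.

Now (F3) gives (1) and (2), and $g\ge1$ gives $k,m\ge2$. By (2), $p-km\in\langle k,m\rangle$. It is divisible by neither $k$ nor $m$, which gives (3).

Finally, $m[C_1]=k[C_2]=\pm[K]$. By Mayer–Vietoris, some class on the Heegaard torus has winding numbers $m$ and $k$. It is primitive because $\gcd(k,m)=1$. This gives (4). ∎

**Proposition 4.2.** *If in addition $p\ge4g-1$, then $M$ is Seifert fibred over the disc with two singular fibres, of orders $k$ and $m$. The regular fibre has height $km$ and is at distance one from $\mu$.*

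*Proof.* Since $K$ has order $p\ge4g-1$, it is a 1-bridge knot by [Bak, Theorem 1.1]. Let $K_0$ be the knot in Proposition 4.1(4). It is 1-bridge, and its exterior has the stated Seifert structure and the same genus $g$.

We claim that $\widehat{HFK}$ has rank $p$ for both knots; compare [Hed], [Ras]. The Alexander grading has width at most $2g-1+p<2p$ [Ras]. So in each $\mathrm{Spin}^c$ structure the reduced complex over $\mathbb F_2[U,V]$ has its generators $C=C_0\oplus C_1$ in two adjacent gradings.

Modulo $UV$, the differential is $U\partial'+V\partial''$, with $\partial'\colon C_1\to C_0$ and $\partial''\colon C_0\to C_1$. The coefficient of $UV$ in $\partial^2$ gives $\partial'\partial''=0$ and $\partial''\partial'=0$. So $\operatorname{rk}\partial'+\operatorname{rk}\partial''\le\frac12\dim C$. Each of $\partial'$ and $\partial''$ computes $\widehat{HF}$ of the lens space in one $\mathrm{Spin}^c$ structure, and so has rank $\frac12(\dim C-1)$. Hence $\dim C=1$, proving the claim.

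In each homology class there is a unique 1-bridge knot with $\widehat{HFK}$ of rank $p$ [Hed, Proposition 3.3]. So $K$ is isotopic to $K_0$, up to orientation. ∎

## 5. First homology of prime order

**Lemma 5.1.** *Let $M$ be Seifert fibred over the disc with two singular fibres, and let $h$ be the regular fibre. Every non-central representation $\pi_1\partial M\to SL(2,\mathbb C)$ with $h\mapsto-1$ extends over $M$.*

*Proof.* The group $\pi_1M$ is generated by $c_1,c_2$ and the central element $h$, with relations $c_1^k=h^{\beta_1}$ and $c_2^m=h^{\beta_2}$. The peripheral subgroup is $\langle h,c_1c_2\rangle$. Choose $u,v\ne\pm1$ with $u^k=(-1)^{\beta_1}$ and $v^m=(-1)^{\beta_2}$, and set
$$c_1\mapsto\begin{pmatrix}u&1\\0&u^{-1}\end{pmatrix},\qquad c_2\mapsto\begin{pmatrix}v&0\\z&v^{-1}\end{pmatrix}.$$
The product is never central, and its trace is arbitrary. So it meets every non-central conjugacy class. ∎

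**Lemma 5.2.** *Let $Y=M_1\cup M_2$ be $SL(2,\mathbb C)$-reducible, with $o_2=1$. Suppose that $M_1$ is as in Lemma 5.1, that $\Delta(h_1,\lambda_2)=1$, and that $M_2(\lambda_1)$ is a lens space. Then $M_2(h_1)$ is $SL(2,\mathbb C)$-reducible.*

*Proof.* Twist an irreducible representation of $M_2(h_1)$ to get one of $M_2$ with $h_1\mapsto-1$. It is not central on the boundary, since otherwise its projectivisation would factor through the cyclic group $\pi_1M_2(\lambda_1)$. By Lemma 5.1 it extends over $Y$, a contradiction. ∎

**Proposition 5.3.** *In Lemma 3.1, suppose that $o_1=o_2=1$. Then $p\ge5$. If $T_1=0$, then Proposition 4.1 applies to $M_1$ with $\mu=\lambda_2$. If $T_1=T_2=0$ and $p$ is odd, then $Y$ is a Motegi manifold.*

*Proof.* Both sides are regular by Proposition 3.2, so Theorem 2.5 applies and $p\ge5$.

Let $T_1=0$. If $M_1(\lambda_2)$ were a non-trivial connected sum, it would have an $SO(3)$-representation with no invariant axis. This would lift to an irreducible $SU(2)$-representation of $M_1$, because $H^2(M_1;\mathbb Z/2)=0$, contradicting regularity. So $M_1(\lambda_2)$ is a lens space, and Theorem 2.5 supplies the two simple slopes.

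Now let $T_1=T_2=0$ and let $p$ be odd. We obtain integers $k_i,m_i$ for both sides. We claim that $p\ge4g_i-1$ for some $i$. This is clear if $2k_1m_1<p$.

Otherwise orient $\lambda_1$ so that $n=k_1m_1$, and apply Lemma 2.4 to $w=(2n-p,2)$. Suppose that $s_w$ is simple for $M_1$. Then $2n-p\in\langle k_1,m_1\rangle$. Adding $p-n$ and using Proposition 4.1(3), we get $k_1m_1=\alpha k_1+\beta m_1$ with $\alpha,\beta\ge1$. This is impossible for coprime $k_1,m_1$.

So $s_w$ is simple for $M_2$, and $2\in\langle k_2,m_2\rangle$. We may assume $k_2=2$. Then $4g_2-1=2m_2-3<p$, which proves the claim.

After relabelling, $M_1$ is Seifert fibred by Proposition 4.2. By Lemma 5.2, the integer homology sphere $M_2(h_1)$ is $SL(2,\mathbb C)$-reducible, so it is $S^3$ [Zen].

The cyclic fillings $h_1$ and $\lambda_1$ of $M_2$ have distance $k_1m_1\ge6$. By the cyclic surgery theorem [CGLS], $M_2$ is a torus knot exterior with meridian $h_1$. Its fibre $h_2$ is at distance one from the lens space slope $\lambda_1$. The same argument with the sides exchanged shows that $M_1$ is a torus knot exterior with meridian $h_2$. ∎

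**Theorem 5.4.** *Let $p$ be a prime. Every $SL(2,\mathbb C)$-reducible closed 3-manifold with first homology $\mathbb Z/p$, other than a lens space, maps with degree one onto a Motegi manifold. Such a manifold exists if and only if $p=abcd\pm1$ with $a,b,c,d\ge2$ and $\gcd(a,b)=\gcd(c,d)=1$.*

*Proof.* The manifold maps with degree one onto a minimal manifold, whose order divides $p$. Split the latter as in Lemma 3.1. Since $o_i^2$ divides $p$, we have $o_1=o_2=1$.

The distance $\Delta(\lambda_1,\lambda_2)$ is at least 5 and divides $p$. So it equals $p$, the prime $p$ is odd, and $T_1=T_2=0$. Proposition 5.3 gives the first assertion and the necessity of the numerical condition. Sufficiency is Motegi's theorem [Mot]. ∎

## 6. Longitudes that are not null-homologous

Call a representation *tame* if every element of its image is diagonalisable.

**Lemma 6.1.** *A non-standard rational homology sphere with $|H_1|\le3$ has a tame irreducible representation.*

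*Proof.* Repeat Lemma 3.1 with "has no tame irreducible representation" in place of "$SL(2,\mathbb C)$-reducible". This is possible because unitary representations and holonomies of closed hyperbolic manifolds are tame.

A minimal example splits with $o_1=o_2=1$ and $p\le3$. The fillings $M_1(\lambda_2)$ and $M_2(\lambda_1)$ have cyclic fundamental groups, so both sides are regular. This contradicts Theorem 2.5. ∎

For the rest of this section, $Y=M_1\cup M_2$ is a rational homology sphere glued from knot manifolds with
$$o_1>1,\qquad o_2=1,\qquad |T_2|\,p\le3.$$
We assume, for contradiction, that $Y$ is $SL(2,\mathbb C)$-reducible.

Any character of the torus that kills $\lambda_1^{o_1}$ extends over $M_1$. In particular, every tame representation of $M_2(\lambda_1)$ extends over $Y$. By Lemma 6.1, $M_2(\lambda_1)$ is $S^3$ or a lens space.

**Proposition 6.2.** *The case $o_1=2$ is impossible.*

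*Proof.* By [GSZ1, Proposition 1.9], $M_1$ maps with degree one onto the twisted $I$-bundle over the Klein bottle, by a map that is a homeomorphism on the boundary and preserves the longitude. So we may assume that
$$\pi_1M_1=\langle a,b\mid aba^{-1}=b^{-1}\rangle,\qquad\lambda_1=b,$$
with peripheral subgroup generated by $b$ and $h=a^2$. Every diagonal representation of the torus with $h\mapsto-1$ extends over $M_1$. The extension is irreducible if $b$ is not sent to $\pm1$. Put $e=\Delta(h,\lambda_2)$.

If $e\ge2$, some character of the torus sends $\lambda_2$ to $1$, $h$ to $-1$, and $b$ to a value other than $\pm1$. It extends diagonally over $M_2$ and irreducibly over $M_1$, a contradiction.

If $e=0$, then $p=1$, and $M_2$ is the exterior of a non-trivial null-homotopic knot in $M_2(\lambda_1)$. By [HL], the zero surgery $M_2(\lambda_2)$ contains no non-separating sphere. By (F4), $M_2$ has an irreducible $SU(2)$-representation with $h=\lambda_2\mapsto-1$. It extends over $Y$, a contradiction.

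If $e=1$, every tame representation of $M_2(h)$ extends over $Y$ after twisting. So $M_2(h)$, which has order $|T_2|$, is $S^3$ or a lens space. The manifold $M_2(\lambda_1)$ is the $\pm p$-surgery on a non-trivial null-homologous knot in $M_2(h)$.

Oriented lens spaces of order at most 3 are determined by their linking forms. So $M_2(\lambda_1)$ agrees, as an oriented manifold, with the same surgery on the unknot. This contradicts Gainullin's theorem that such an agreement characterises the unknot among null-homologous knots in an L-space [Gai]. ∎

**Proposition 6.3.** *It is impossible that $o_1$ and $p$ are odd, $T_2=0$, and $M_2$ is atoroidal.*

*Proof.* It suffices to find an irreducible representation of $M_2$ that sends $\lambda_1$ to an element of order $o_1$. Such a representation is diagonalisable on the torus, and so extends over $Y$.

Suppose that $M_2$ is Seifert fibred. It then fibres over the disc with two singular fibres, and $\Delta(h_2,\lambda_1)=1$ because $M_2(\lambda_1)$ has cyclic fundamental group. Let $\omega$ be a primitive $o_1$-th root of unity. Lemma 5.1 gives a representation with $h_2\mapsto-1$ and $\lambda_1\mapsto\operatorname{diag}(\omega,\omega^{-1})$. As $p$ is odd, $\lambda_2$ has an eigenvalue $-\omega^j\ne1$. So the representation is irreducible.

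Suppose that $M_2$ is hyperbolic. The core of $M_2(\lambda_1)$ lifts to a hyperbolic knot $\tilde K\subset S^3$ with a free symmetry of order $p\in\{1,3\}$. The orbifold with cone angle $2\pi/o_1$ along $\tilde K$ is hyperbolic, unless $o_1=3$ and $\tilde K$ is the figure-eight knot ([BP], [CHK]).

If the orbifold is hyperbolic, Mostow rigidity extends its holonomy to $\pi_1M_2/\langle\!\langle\lambda_1^{o_1}\rangle\!\rangle$. The extension preserves orientation because $p$ is odd. The figure-eight knot has no symmetry of order 3, so in that case $p=1$. Its group maps onto $A_4\subset SO(3)$, with the meridian of order 3.

In either case we have an irreducible $PSL(2,\mathbb C)$-representation in which $\lambda_1$ has order $o_1$. It lifts to $SL(2,\mathbb C)$ because $H^2(M_2;\mathbb Z/2)=0$. Since $p$ and $o_1$ are odd, one of the two lifts sends $\lambda_1$ to an element of order $o_1$. ∎

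## 7. The main theorem

**Theorem 7.1.** *Let $Y$ be a rational homology 3-sphere such that $|H_1(Y)|$ is less than $16$, or is odd and less than $35$. If $Y$ is not standard, then there is an irreducible representation $\pi_1(Y)\to SL(2,\mathbb C)$. Both bounds are sharp.*

*Proof.* The hypothesis on the order passes to divisors. So we may assume that a counterexample $Y$ is minimal, and split it as in Lemma 3.1.

*Step 1: no splitting has $o_1=o_2=1$.* Otherwise $p\ge5$ by Proposition 5.3. If $|H_1(Y)|<16$, then $|T_1||T_2|\le3$. If $|H_1(Y)|$ is odd, Lemma 3.1(2) applies. In either case we may label the sides so that $T_1=0$. Then $p\ge km+k+m\ge11$.

Suppose that $T_2=0$. If $p$ is even, then $k$ and $m$ are odd, so $p\ge23$. If $p$ is odd, then $Y$ is a Motegi manifold, so $p\ge35$. Both are excluded.

Hence $T_2\ne0$, which forces $p=11$, $|T_2|=3$ and $\{k,m\}=\{2,3\}$. Proposition 4.2 applies to $M_1$. The standard manifold $M_2(\lambda_1)$ has odd order, so it is a lens space. By Lemmas 5.2 and 6.1, $M_2(h_1)$ is a lens space too.

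Since $\Delta(h_1,\lambda_1)=6$, the manifold $M_2$ is Seifert fibred [CGLS]. It fibres over the disc with two singular fibres, whose orders have greatest common divisor $|T_2|=3$. So the height of $h_2$ is divisible by 3. The fibre $h_2$ is at distance one from both cyclic slopes, so $\lambda_1=\pm6h_2\pm h_1$. Comparing heights in $M_2$ gives $11\equiv\pm1\bmod18$, which is false.

*Step 2: the remaining splittings.* We may now assume $o_1>1$. By Lemma 3.1(1), $o_2=1$ and $|T_2|p\le3$. Proposition 6.2 excludes $o_1=2$, so $o_1$ is odd and $|H_1(Y)|\in\{9,25,27\}$. Then $T_2=0$ by Lemma 3.1(2).

Suppose that an essential torus in $M_2$ bounds $M_2'\subset M_2$, and let $M_1'$ be the complement of $M_2'$ in $Y$. The group $T_1'\cong H_1(M_1',\partial M_1')$ surjects onto $T_1$, so $T_2'=0$ again. By Step 1, $o_1'>1$. By Haken finiteness we may therefore assume that $M_2$ is atoroidal. This contradicts Proposition 6.3.

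*Sharpness.* Two suitably oriented trefoil exteriors form a Motegi manifold of order 35.

For order 16 we use one of the Seifert fibred manifolds listed in [SZ2]. It is aspherical, with fundamental group
$$\langle x,y,z,h\mid h\text{ central},\ x^2h=y^4h=z^4h^{-1}=xyz=1\rangle,$$
and its first homology has order $32\,|\frac12+\frac14-\frac14|=16$.

An irreducible representation would send $h$ to $\pm1$. If $h\mapsto1$, then $x$ is central and the image is abelian. If $h\mapsto-1$, then $\operatorname{tr}x=0$ and $(\operatorname{tr}y)^2=(\operatorname{tr}xy)^2=2$. Hence $\operatorname{tr}[x,y]=2$, and the representation is reducible. ∎
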